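\documentclass[centertags,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\def\F{\mathbf F}\def\K{\mathbf K}\def\P{\mathbf P}
\def\fq{\mathbf F_{q^2}}
\def\cH{\mathcal H}\def\GK{\mathcal{GK}}\def\cW{\mathcal W}
\def\fR{\mathfrak R}\def\fp{\mathfrak p}\def\bx{\mathbf x}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{On maximal curves whose genus is large compared with $q^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\fq$-maximal curves of genus $g\ge Cq^{3/2}$ are classified, where
$C$ is an absolute constant:
\begin{enumerate}
\item Each of them is a Galois quotient of the Hermitian curve or, when
$q$ is a cube, of the Giulietti--Korchm\'aros curve.
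\item The exponent $3/2$ is best possible in every characteristic.
\item Consequently every $\fq$-maximal curve has genus $q^2/2m+O(q)$ for
some positive integer $m$.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}

A projective, geometrically irreducible, non-singular curve $X$ of genus
$g$ over $\fq$ is \emph{$\fq$-maximal} if it has $q^2+1+2qg$ rational
points. The largest possible genus is $q(q-1)/2$, and only the Hermitian
curve $\cH$ has it \cite{ihara,rs}. Sharpening \cite{ft}, Korchm\'aros and
Torres \cite{kt2} proved that
\begin{equation}\label{kt}
g\le\lfloor(q^2-q+4)/6\rfloor,\quad\text{or}\quad
g=\lfloor(q-1)^2/4\rfloor,\quad\text{or}\quad g=q(q-1)/2 .
\end{equation}
Their conjecture on the gap between Halphen's and Castelnuovo's numbers
was settled by Tafazolian \cite{taf}.

The three values in \eqref{kt} are genera of quotients of $\cH$. Further
down, for $q=n^3$, one meets the Giulietti--Korchm\'aros curve
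$$\GK:\qquad x^n+x=y^{n+1},\qquad z^{n^2-n+1}=y^{n^2}-y .$$
It has genus $g_*=(q^{5/3}-2q+q^{2/3})/2$, and $\cH$ does not cover it when
$n>2$ \cite{gk}. Ma and Wang \cite[Thm. A]{mw2} have shown, for $q\ge125$,
that maximal curves of genus $g>g_*$ are Galois quotients of $\cH$, and
that $\GK$ is the only one of genus $g_*$. We show that these two curves
account for all maximal curves down to the order of magnitude $q^{3/2}$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every $\fq$-maximal curve of
genus $g\ge Cq^{3/2}$ is $\fq$-isomorphic either to a quotient $\cH/G$ or,
with $q$ a cube, to a quotient $\GK/G$, where $G$ is a group of
automorphisms.
\end{theorem}

The exponent cannot be lowered. For every prime power $n>2$ and $q=n^4$
there is an $\fq$-maximal curve of genus $(q^{3/2}-q)/2$ which is not
covered by $\cH$ \cite[Thm. A]{mw1}, and in each characteristic infinitely
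many of these $q$ are not cubes. We have not computed $C$, so that for small
$q$ the explicit results of \cite{kt2,mw2} are not superseded. The gaps in
\eqref{kt} continue as follows.

\begin{corollary}\label{cor}
There is an absolute constant $C'$ such that the genus of every
$\fq$-maximal curve satisfies $|g-q^2/2m|\le C'q$ for some integer $m\ge1$.
\end{corollary}

As in \cite{kt2}, we embed $X$ in a Hermitian variety and place it on a
surface $S$ of small degree $s$. As in \cite{mw2}, we study by means of
heights the sections of $S$ by the osculating hyperplanes of $X$, and the
pencil which their tangent directions define. If the degree $e$ of this
pencil is one, then $X$ is a quotient of $\cH$. Sect.~\ref{s4} proves this
along the general lines of \cite[Sects. 9--13]{mw2}, but in the whole range
$s^2=o(q)$.

Most of the work concerns the case $e>1$. There the fibres of the pencil
lie on curves of small degree, which we call chords. The chords sweep out a
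threefold whose equations we control through the Hodge index theorem, used
in the manner of Mumford \cite{mum} (Sects.~\ref{s5}, \ref{s6}). On this
threefold they turn out to be lines of a local projective geometry. The
classical construction of coordinates by projection from two centres then
yields a Galois cover of $X$ by a maximal curve in $\P^3$
(Sect.~\ref{s7}). Such curves are determined in Sect.~\ref{s8}.

\section{Background}

{\bf Convention.} We work over an algebraically closed field $\F\supset\fq$
of characteristic $p$. This is harmless, since isomorphisms between maximal
curves of genus at least two descend to $\fq$ from any extension
\cite[Lemma 2.2]{mw2}. We consider a sequence of maximal curves with
$g/q^{3/2}\to\infty$. It suffices to prove the conclusion of
Theorem~\ref{main} for infinitely many of them, so we pass to subsequences
freely. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ for
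$A\lesssim B\lesssim A$, while {\em $A\ll B$ means $A=o(B)$}. Higher
derivatives are Hasse derivatives, and powers of vectors are taken
coordinatewise.

\subsection{The Hermitian embedding}
Let $F$ raise coordinates to the $q$-th power, and put $\bar Z=F(Z)$. Write
$P\cdot Q=\sum P_iQ_i$, and let $P^\perp$ be the corresponding hyperplane.
By \cite[Thms. 2.5, 3.6]{kt1}, $X$ embeds over $\fq$ as a non-degenerate
curve of degree $d=q+1$ in some $\P^r$, in such a way that $(FP)^\perp$ cuts
out $qP+F^2P$. Thus
\begin{equation}\label{fund}
\operatorname{div}(P\cdot Q)=\{Q=FP\}+\{P=FQ\}\quad\text{on }X\times\bar X .
\end{equation}
This divisor determines the form. Hence $r$ depends only on $X$, and
automorphisms of $X$ extend to collineations preserving the form. If $r=2$
then $X=\cH$, so assume $r\ge3$. By \emph{conjugation} we mean applying $F$
and interchanging the two factors.

We recall from \cite{sv,gv} that if the generic tangent line of a curve has
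contact $\epsilon>2$, then $\epsilon$ is a power of $p$, and it is the
largest one such that this line is defined over the field of $\epsilon$-th
powers.

\subsection{Hilbert functions}
By Castelnuovo's bound \cite[Sect. 2.1]{kt2}, a line bundle of degree $D$
which maps a curve of genus $\rho>0$ birationally satisfies
\begin{equation}\label{cast}
h^0\lesssim D^2/\rho .
\end{equation}

\begin{lemma}\label{bez}
Let $Z$ be a finite open subscheme of the zero scheme of some polynomials
in $x_1,\dots,x_n$. If these have degree at most $l$ (resp.\ at most $l_i$
in $x_i$), then the polynomials of degree at most $nl$ (resp.\ at most
$nl_i$ in $x_i$) map onto $\mathcal O_Z$.
\end{lemma}
\begin{proof}
Enlarging $Z$, we may assume that there are $n$ polynomials $f_j$. Write
$f_j(x)-f_j(y)=\sum a_{ij}(x,y)(x_i-y_i)$. Then $\det(a_{ij})$ is a
non-degenerate tensor in $\mathcal O_Z\otimes\mathcal O_Z$ \cite{ss}, so its
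coefficients with respect to $y$ span $\mathcal O_Z$.
\end{proof}

Let $T\subset\P^n$ be a scheme of pure dimension $N$ on which certain forms
of degree $l$ vanish, and whose components are components of their zero set.
Applying the lemma to a general linear section gives the bound of Chardin
and Philippon \cite{cp} for the Hilbert function $H_T(m)$, $m\ge nl$. We
state it together with Chardin's bound \cite{ch}:
\begin{equation}\label{hilb}
\begin{aligned}
H_T(m)&\ge\deg T\,\tbinom{m-nl+N}{N},\\
H_T(m)&\le\deg T\,\tbinom{m+N}{N}\quad\text{for all $m$, if $T$ is reduced}.
\end{aligned}
\end{equation}

\begin{lemma}\label{clos}
Let $Z\subset\P^r$ be integral and geometrically reduced over some field,
let $Z'$ be its generic projection to $\P^{\min(r,6)}$, and let $l\ge1$.
\begin{enumerate}
\item There are $l\le l'\lesssim l$ and an integral variety $T\supset Z'$
such that the forms of degree $l'$ vanishing on $Z'$ vanish on $T$, and
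define $T$ as a smooth scheme at the generic point of $Z'$. Moreover
$l^{\dim T}\deg T\lesssim H_Z(l')$.
\item If $\dim T\le4$ and $\deg T\le l$, then $Z$ lies on a unique integral
variety of the same dimension and degree as $T$, and this is smooth at the
generic point of $Z$.
\item Suppose that $N=\dim Z\le1$, that $H_Z(m)\lesssim am^{N+1}$ for all $m$,
and that $a^2\ll\deg Z$. Then $Z$ lies on a unique integral variety of
dimension $N+1$ and degree $O(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $c$ be a large absolute constant. For some $l_1=c^{2i}l$ with
$i\le6$, the forms of degrees $l_1$ and $c^2l_1$ vanishing on $Z'$ have zero
sets of the same dimension along $Z'$. Let $T$ be a component of this
dimension of the second set, and put $l'=cl_1$. The scheme structure which
the forms of degree $l'$ define generically on $T$ has the same Hilbert
function in degree $l'$ as $T$ and $Z'$. By \eqref{hilb} it is geometrically
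reduced, and $\deg T$ is bounded as stated. So some Jacobian minor, of
degree at most $6l'\le c^2l_1$, does not vanish on $T$. It therefore does not
vanish on $Z'$.

(2) Put $N=\dim T$. The generic projection of $Z$ to $\P^{N+1}$ lies on
only one hypersurface of degree at most $\deg T$, and not in its singular
locus. This gives uniqueness and smoothness. For existence use induction on
$r\ge7$. The projections of $Z$ from two independent generic points lie on
varieties $T_1,T_2\subset\P^{r-1}$. By uniqueness these project, finitely
and birationally, onto the same $T_{12}\subset\P^{r-2}$. Take the main
component of $T_1\times_{T_{12}}T_2\subset\P^r$.

(3) Apply (1) and (2) with $a\ll l\ll\deg Z/a$.
\end{proof}

\subsection{Surfaces and collineations}
On normal surfaces we use Mumford's intersection numbers. For nef divisors
$A,B,N$ the Hodge index theorem gives
\begin{equation}\label{rkt}
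(A\cdot B)\,N^2\le2(A\cdot N)(B\cdot N).
\end{equation}
For effective divisors $A,B,E$ on a smooth surface, with $E$ smooth at $z$,
\begin{equation}\label{min}
(A\cdot B)_z\ge\min\{(A\cdot E)_z,(B\cdot E)_z\}.
\end{equation}

\begin{lemma}\label{coll}
Let $\chi,\chi'$ be separable dominant rational maps from a variety of
dimension $N\ge2$ to $\P^N$. If hyperplanes pull back under $\chi$ and
$\chi'$ to the same family of germs at a general point, then $\chi$ and
$\chi'$ differ by a collineation.
\end{lemma}
\begin{proof}
By Bertini's theorem the general members of both linear systems are
integral. Hence the systems coincide.
\end{proof}

\section{On the surface through a maximal curve}\label{s3}

From now on $\K=\F(X)$, and $P\in X(\K)$ is the generic point, with tangent
line $\tau$. The \emph{height} of a projective point over a finite extension
$\K'$ of $\K$ is the degree of the corresponding map, divided by
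$d[\K':\K]$. Heights of forms, linear spaces and varieties are those of
their coefficient, Pl\"ucker and Chow vectors. We use Gauss's lemma and
B\'ezout's inequality in the following forms. The height of a product of
forms is the sum of the heights. The section of a variety $Y$ by a form of
degree $m$ and height $\theta$ has height at most $m\hgt Y+\theta\deg Y$. If
$Y$ is constant, a proper section by a linear space $\Lambda$ has height at
most $\deg Y\hgt\Lambda$. Put
$$b=FP,\qquad x=F^{-1}P,\qquad\lambda'=\hgt\tau=2+(2g-2)/d .$$
Thus $\hgt b=q$. The derivatives $h_j=D^{(j)}P$ along $X$ are linear forms
of height $O(j\lambda')$ for $j\ge1$, and they vanish at $b$ for $j<q$.

By \eqref{cast} and Lemma~\ref{clos}(3), $X$ lies on a surface $S$ over
$\fq$ of degree $s\lesssim q^2/g$. So
$$s^2\ll q,\qquad\text{and}\qquad\lambda:=q/s\gg s .$$
As $X\not\subset\operatorname{Sing}S$, we may regard $X$ as a curve on the
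minimal resolution $S_0$ of the normalization of $S$. Let $X^*$ be its
numerical pull-back from the normalization, and let $L$ and $K$ be the
hyperplane and canonical classes. Adjunction for a general projection to
$\P^3$ gives $KX\le sd$, and $X^2\le d^2/s$. Therefore $X^2\ge g$ and
$\lambda'\le\lambda+s+3$.

Let $u,v$ be general affine coordinates on $S$. Their ramification divisor
$\fR\sim K+3L$ satisfies $s\le\fR L\le s^2$. It is nef, because extremal
rays have length at most $3$ and $K$ is non-negative on exceptional curves.

\subsection{The osculating sections}
Put $C_P=\bar S\cap P^\perp$ and $C_Q=S\cap Q^\perp$; the same symbols
denote the pull-backs to the resolutions. Let $C$ be the normalization of
$C_P$ over $\bar\K$, and $\rho$ its genus. On $C$ consider the function
$$\nu(Q)=(\partial_uP\cdot Q)/(\partial_vP\cdot Q),\qquad e:=\deg\nu .$$
Up to sign, $\nu(Q)$ is the slope of $C_Q$ at $P$.

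\begin{lemma}\label{sec}
The curve $C_P$ is geometrically integral, and $\lambda'\ge\lambda$. The
points $b$ and $x$ are smooth on $C_P$ and are not base points of $\nu$, and
$\nu$ is unramified at both.
\end{lemma}
\begin{proof}
No component of $C_P$ is constant, so each is nef. By \eqref{rkt} each meets
$\bar X$ with multiplicity at least $X^2/2d>1$. Now $C_P\cdot\bar X=b+qx$.
The unique component through $b$ is reduced and defined over $\K$, so it
cuts out all of $b+qx$. Hence there is no other component. It follows that
$C_P$ spans $P^\perp$.

The finite scheme $\bar S\cap\tau^\perp$ contains $b$ and has height at most
$s\lambda'<2q$. So $\lambda'\ge\lambda$, and $b$ is a simple point of it.
Since $\hgt T_PS\le\fR X/d\lesssim s$, a base point of $\nu$ has height
$O(s^2)$, so $b$ is not one. These facts say that the pairing between the
affine cones over $T_PS$ and $T_b\bar S$ is non-degenerate. Conjugation
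gives the same at $(P,x)$.
\end{proof}

In particular $X^2\asymp q\lambda$, and $AX\asymp\lambda AL$ for nef $A$ by
\eqref{rkt}. Note also that $C_b$ is defined over $\K^q$, and that $P$ is a
point of degree $q$ on it. So a section of a line bundle on $C_b$, defined
over $\K^q$, which vanishes at $P$ does so to order at least $q$.

The \emph{size} of a rational map on $S$, or of a finite set of functions,
is its degree on a general hyperplane section, divided by $s$. We have:
\begin{enumerate}
\item[(S1)] A non-zero function of size $\ll\lambda$ is regular and non-zero
at $P$. A map of size $\theta\ll\lambda$ sends $P$ to a point of height
$\asymp\theta$. Indeed its mobile system $A$ has $AX\asymp q\theta$, and by
\eqref{min} base points absorb at most $A^2\le\theta^2s$.
\item[(S2)] The derivatives of order at most $j$ of the coordinates with
respect to $u,v$ have poles bounded by $O(j)(\fR+L)$, hence size
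$O(j\fR L/s)$. First derivatives of a function of size $\theta$ have size
$O(\theta+\fR L/s)$.
\item[(S3)] A non-zero binary form in $du,dv$ which vanishes on $\tau$ has
height at least $\lambda$. Indeed the slope of $\tau$ has height $\lambda'$.
\end{enumerate}

\subsection{The focal divisor}
Let $\cW$ be the normalization of $\{P\cdot Q=0\}\subset X\times\bar S$,
taken after a finite extension $\K'/\K$ as large as needed. We divide
intersection numbers on $\cW$ and its blow-ups by $d[\K':\K]$, and identify
points of $C$ with sections. Let $L$ and $f$ be the hyperplane classes of
$\bar S$ and $X$. For a divisor $A$ put
$$\deg A=Af,\qquad\hgt A=AL,\qquad\|A\|^2=-(A-(\deg A/s)L)^2 .$$
Since $f^2=0$ and $Lf=L^2=s$, the Hodge index theorem gives
\begin{equation}\label{hodge}
\Big|AA'-\frac{\deg A\hgt A'+\deg A'\hgt A-\deg A\deg A'}{s}\Big|
\le\|A\|\,\|A'\| .
\end{equation}
For nef $A$ we have $\|A\|^2\le2\deg A\hgt A/s$. The divisor of $dP\cdot Q$ is
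\begin{equation}\label{focal}
b+R+B+V\equiv L+(\lambda'-1)f .
\end{equation}
Here $b+R$ is a fibre of $\nu$, $B$ is the base divisor of $\nu$ on $C$, and
$V\ge0$ is vertical. Put $\delta=1+\rho/s$.

\begin{proposition}\label{num}
\begin{enumerate}
\item We have $\fR L\asymp s\delta$ and $\lambda'-\lambda\lesssim\delta$.
Both $\|b\|^2$ and $d^2/s-X^2$ are $O(q\delta)$. Both $X^{*2}-X^2$ and the
Picard number of $S_0$ are $O(\delta^2s)$.
\item We have $\hgt(R+B+V)\lesssim s\delta$, and
$(b+R)\cdot z\ge\lambda-O(s\delta)$ for all $z\in C$.
\item If $e>1$, then $e\lesssim\delta^2s/\lambda\ll\delta^2$,
$\rho\asymp s\delta$ and $R\cdot b\asymp q\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Take $\K'/\K$ purely inseparable of large degree, and pass to the
minimal resolution of the normalized graph of $\nu$. Let $A$ be its canonical
class plus $2L+2\nu^*\mathcal O(1)$. Then $A$ is nef, for the same reason as
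$\fR$. We have $\deg A\lesssim s\delta$, and adjunction for a plane
projection of $C_P$ gives $\hgt A\lesssim s^2$. Adjunction for $b$ and
\eqref{hodge} yield
$$\|b\|^2\le2\lambda+A\cdot b\lesssim q\delta+s\sqrt\delta\,\|b\| .$$
So $\|b\|^2\lesssim q\delta$ on this model, and a fortiori on $\cW$.

Put $\delta_0=\fR L/s$. Restriction to hyperplane sections gives
$p_g\lesssim\delta_0^2s$ and $b_1\lesssim\delta_0s$, while $\fR^2\ge0$ gives
$-K^2\lesssim\delta_0s$. By Noether's formula the Picard number is
$O(\delta_0^2s)$.

Over a singular point of the normalization which lies on $X$, let
$Z=\sum m_iE_i$ be the exceptional part of a general hyperplane section
through that point. The curve $X$ meets a single $E_i$, say $E_0$,
transversally, and $m_0=1$. If $\sum c_im_iE_i$ is the part of $X^*-X$ over
the point, its contribution to $X^{*2}-X^2$ is
$$c_0=\sum_{i<j}m_im_j(E_iE_j)(c_i-c_j)^2-\sum_im_i(ZE_i)c_i^2 .$$
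Apply Cauchy--Schwarz along a chain joining $E_0$ to some $E_i$ with
$ZE_i<0$. It shows that $c_0$ is at most the number of the $E_i$. Hence
$X^{*2}-X^2\lesssim\delta_0^2s$.

By Lemma~\ref{sec}, the derivative of $P\cdot Q$ normal to $X$, evaluated at
$(P,FP)$, is a non-zero section of degree $d^2-X^2$ on $X$. At every rational
point where it does not vanish, the sections $b$ and $x$ meet on $\cW$.
There are $d^2+q(2g-2)$ rational points, and $\bar X^*$ pulls back to $b+qx$.
So
\begin{equation}\label{bb}
-b^2\ge(q/d)(2g-2-X^{*2})=(q/d)\big(KX-O(\delta_0^2s)\big).
\end{equation}
As $KX+3d\asymp q\delta_0\gg\delta_0^2s$, we get $\delta_0\lesssim\delta$.
The converse is adjunction. The remaining assertions follow from
$2g-2=X^2+KX$ and $\lambda'\ge\lambda$.

(2) By \eqref{focal} the height in question is $s\lambda'-q$. Since $L$ is
positive on vertical curves, $V\cdot z\le\hgt V$. The divisor of
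$(\partial_uP+c\,\partial_vP)\cdot Q$, with $c\in\F$ general, is
$B+Z\equiv L+O(\delta)f$, and $Z\cdot z\ge0$. Subtract this from
\eqref{focal}.

(3) The nef class of $\nu$ has degree $e$ and height $O(s\delta)$, and its
intersection with $b$ is $\lambda'$. By \eqref{hodge},
$e\lambda-\lambda'\lesssim\delta+\delta\sqrt{eq}$, whence the bound for $e$.
In particular $\delta\to\infty$. Finally $R\cdot b=-b^2+O(q)$ by
\eqref{focal}, and we use \eqref{bb}.
\end{proof}

On $S_0$ put $\|A\|^2=(AL)^2/s-A^2$. Let $A$ be a reduced curve of degree $D$
without exceptional components. Adjunction gives $-A^2\le\fR A$, and
$\fR A\lesssim\delta D+\delta\sqrt s\,\|A\|$. Hence
\begin{equation}\label{neg}
\|A\|^2,\ p_a(A)\lesssim D^2/s+\delta^2s,\qquad
\fR A\lesssim\delta D+\delta^2s .
\end{equation}

\section{On maximal curves with $e=1$}\label{s4}

\begin{theorem}\label{herm}
If $e=1$, then $X\cong\cH/G$, and every automorphism of $X$ lifts to $\cH$.
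\end{theorem}

Here $C=\P^1$ and $\delta=1$. We need three claims.

\begin{claim}\label{c1}
After a finite extension of $\K$, the surface $\cW$ is a $\P^1$-bundle.
\end{claim}
\begin{proof}
Let $A\ne\bar X$ be a curve on the normalization of $\bar S$, and let
$z\in C$ lie over $A$. Then $A\cdot\bar X^*\ge b\cdot z\ge\lambda/2$ by
Proposition~\ref{num}(2).

Consider a fibre of the minimal resolution of $\cW$ over $\K$ itself. If it
is reducible, its largest multiplicity is attained on a $(-1)$-curve, which
is not exceptional. So all multiplicities are at most $s$. The curve $qx$
maps isomorphically to $\bar X$. It meets the fibre at one point with
multiplicity $q$, and any exceptional curve with multiplicity at most one.
At most two components pass through that point, and they cross
transversally. So one non-exceptional component accounts for at least $q-s$.
The others have total $\bar X^*$-degree at most $s+1<\lambda/2$, and are
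therefore exceptional. Thus $\cW$ has irreducible fibres.

Fix a place of $\K$, with value group $\mathbf Z$. Let $w$ be a general ratio
of linear forms vanishing at the reduction of $x$, so that
$\operatorname{ord}w(x)=1/q$. The discs of $\P^1$ on which $w$ has
non-constant reduction are Galois conjugate. If there is only one, we have
good reduction. Otherwise let $D$ be the smallest closed disc containing them
all. It is determined by two poles of $w$, and $w$ has a finite constant
reduction on $D$. The point $x$ is purely inseparable, hence equidistant
from the conjugate discs. So its residue class relative to $D$ contains no
pole, and $0<\operatorname{ord}_Dw\le1/q$. But $\operatorname{ord}_Dw$ has
denominator at most $s^2<q$, a contradiction.
\end{proof}

The classes $L,f$ now span the N\'eron--Severi space of $\cW$, and
$z\cdot z'=(\hgt z+\hgt z'-1)/s$ for $z,z'\in C$. So the differential of
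$C\to\P^r$ at $x$ vanishes on a divisor of normalized degree
$-x^2-(\lambda'-2)/q\le2/q$. By conjugation:
\begin{equation}\label{diff}
\parbox{0.82\textwidth}{in parametrizations of $C_b$ with good reduction,
the differential at $P$ vanishes on a divisor of normalized degree at most $2$.}
\end{equation}

\begin{claim}\label{c2}
For generic $Q\in\bar S$, the pencil cut out on $C_Q$ by $T_Q\bar S$ has
degree one.
\end{claim}
\begin{proof}
Let $\operatorname{Ch}$ be the Chow form of $S$, and let $w_0,w_1$ be tangent
vectors of size $O(1)$ at $Q$. The assertion means that
$\operatorname{Ch}(Q,w_1,\eta)/\operatorname{Ch}(Q,w_0,\eta)$ is fractional
linear in the linear form $\eta$. This is expressed by cross-ratio identities
of degree $4$ in the values of $\operatorname{Ch}$, hence of size $O(s)$.
They hold on $\bar X$, so they hold on $\bar S$ by (S1).
\end{proof}

Let $Q$ be the generic point of $C$, let $y=-\nu(Q)$, and let $\iota$ be the
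parametrization of $C_Q$ by polynomials of degree $s$ for which $\iota(0)=P$
and $u=u(P)+\xi+O(\xi^3)$. For a general constant linear form $\eta$ write
$\eta\cdot\iota(\xi)/\eta\cdot P=\sum_{j\le s}f_j\xi^j$.

\begin{claim}\label{c3}
Each $f_j$ is a polynomial in $y$.
\end{claim}
\begin{proof}
Fix $a\in C$, and put $c=\partial_vP\cdot Q$. By Hensel's lemma for the place
$a$, the curve $C_Q$ is a graph over the disc $|u-u(P)|<|c|^2$. The function
$\xi$ is univalent there, and by its normalization it maps this disc onto
$|\xi|<|c|^2$. As $\eta\cdot\iota$ has no zero on the disc, $f_j$ has a pole
of order at most $2j\operatorname{ord}_ac$.

Suppose that $f_j$ has poles other than $y=\infty$. They lie in $B$; let $m$
be their total multiplicity in $B$. One of them, say $a$, has height
$O(s/m)$ by Proposition~\ref{num}(2). The zero divisor $Z$ of $f_j$ on $\cW$
has degree $O(sm)$. Also
$$\textstyle\sum f_j\xi^j=\operatorname{Ch}(Q,w_0+\xi w_1,\eta)/
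\operatorname{Ch}(Q,w_0,\eta),$$
where now $w_0,w_1$ are universal expressions in derivatives of bounded order
of $P$ and $Q$. So $\hgt Z\lesssim s^2$, and therefore $Z\cdot a\lesssim s$.

On the other hand $a\cdot b\ge\lambda-1$. By \eqref{min}, the poles of
$f_j(b)$ at the places where $a$ meets $b$ have normalized degree at least
$\lambda-O(s)$. These places do not depend on $u,\eta$, so we may assume that
at each of them $u$ is a local coordinate on $X$ and $\eta\cdot P$ is a unit.
In a good parameter $\zeta$ on $C_b$ write
$u=u(P)+u_1\zeta+u_2\zeta^2+\cdots$. Then
$\zeta=(\xi/u_1)/(1+u_2\xi/u_1^2)$, so that $u_1^{2j}f_j(b)$ is integral.
Now \eqref{diff} gives $\lambda\lesssim s$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{herm}]
Interchanging $u$ and $v$ gives a parameter $\zeta$ in which $\iota$ is
regular at $y=\infty$. Here $u=u(P)+\zeta/y+u_2\zeta^2+\cdots$ and
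$1/\xi=y/\zeta-y^2u_2$. Replace $1/\xi$ by $1/\xi+u_2(\infty)y^2$. Then $f_j$
becomes a polynomial of degree at most $j$. So
$$\psi(z_0:z_1:z_2)=\psi(1:\xi:y\xi)=\iota(\xi)$$
is given by ternary forms of degree $s$ over $\bar\K$. The map
$\psi:\P^2\dashrightarrow S$ is \'etale at $O=(1:0:0)$. It has degree $s$,
since its fibre over $P'$ is $C_P\cap C_{P'}$. As $\deg S=s$, it has no base
points. Thus $Y=\psi^*X$ is a plane curve of degree $d$.

The line $\ell$ with equation $z_2=y(x)z_1$ maps onto $C_x$. It cuts out
$O+qO'$ on $Y$, where $\psi(O')=F^{-2}P$. The map $\psi$ is \'etale at $O'$,
because $C_P$ and $C_{F^{-2}P}$ are transversal at $x$. Let $P'$ move on $X$
near $F^{-2}P$. Then $P\cdot FP'$ vanishes to order $q^2$, so the function
$y$ on $Y$ agrees with $-\nu(FP')$ to order $q^2$. The latter is the $q$-th
power of a function which restricts to a coordinate
$(\alpha\xi+\beta)/(\alpha'\xi+\beta')$ on $\ell$. Hence
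$$\Psi=z_2(\alpha'z_1+\beta'z_0)^q-z_1(\alpha z_1+\beta z_0)^q$$
vanishes on $Y$ to order $q^2$ at $O'$. It vanishes to order $q$ at $O$,
since $(\beta/\beta')^q=y(b)$ is the slope of the line which maps onto $C_b$.
So $\Psi/\ell^q$ is regular on $Y$, and is the restriction of a linear form.
Therefore $Y$ has an equation $\sum a_{ij}z_iz_j^q=0$. If the matrix were
singular, all components of $Y$ would be rational. So it is non-singular, and
$Y\cong\cH$ by Lang's theorem.

Push-forward maps the dual plane to the complete system $|L|$, by forms of
degree $s$. The tangent to $Y$ at $z$ has contact $q>s$, so it goes to
$C_{F\psi(z)}$. Thus the dual curve of $Y$, of degree $d>s^2$, maps into
$\bar S$. Since $\bar S$ is cut out by forms of degree at most $s$, the whole
dual plane maps onto $\bar S$. Let $\sigma$ be an automorphism of $X$,
extended to $S$. By Lemma~\ref{coll}, every component of the fibre product of
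$\psi$ and $\sigma\psi$ is the graph of a collineation. For $\sigma=1$ this
says that $\psi$ is Galois. Its group $G$ preserves $Y$, and $X=Y/G$. For
arbitrary $\sigma$ it gives the lifting.
\end{proof}

\section{On chords and focal points}\label{s5}

From now on $e>1$. Put $t=s/\delta$ and $\mu=\lambda/\delta$. By
Proposition~\ref{num}(3),
$$e\ll\delta^2,\qquad e/\delta\le t\ll\mu\lesssim s\delta/e .$$

\subsection{Chords}
Consider a birational linear system of degree $\theta s$ on $C$, where
$\theta\ge1$. Multiplying its sections by $\nu^i$ for $i\le\theta s/e$ and
using \eqref{cast}, we find that
\begin{equation}\label{fib}
\text{its restriction to the generic fibre of $\nu$ has rank $O(\theta e/\delta)$.}
\end{equation}
By Lemma~\ref{clos}(3) this fibre lies on a unique curve of degree
$O(e/\delta)$, integral over $\bar\K(\nu)$. We call it the \emph{chord}. By
B\'ezout's theorem, forms of degree $\ll\delta$ which vanish on the fibre
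vanish on the chord. Specialize $\nu$ to $\nu(b)$, and let $\ell^*$ be a
component through $b$ of the limit of the chord.

\begin{lemma}\label{chord}
We have $\hgt\ell^*\lesssim t\lambda$, and $h_j$ vanishes on $\ell^*$ for
$j\ll\mu$.
\end{lemma}
\begin{proof}
Take the monomials of degree at most $ce/\delta$ in each of two general
coordinates, and at most $ct$ in $\nu$. For a large constant $c$, their span
on $C$ has dimension less than half their number, by \eqref{cast}. They are
sections of a divisor of height $O(s^2)$ on $\cW$. Allow coefficients from a
divisor on $X$ of degree $c'\lambda d$, with $c'$ a large constant. A
resulting non-zero section contains at most $(c'\lambda+O(s))d$ fibres. So a
count of dimensions gives a relation of height $O(\lambda)$. It holds on the
chord. Divide it by the highest possible power of $\nu-\nu(b)$, and put
$\nu=\nu(b)$. We get a non-zero form of height $O(t\lambda)$ which vanishes on
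a general plane projection of $\ell^*$. This proves the first assertion. If
$h_j$ does not vanish on $\ell^*$, then
$q\lesssim t\lambda+j\lambda e/\delta$, and so $j\gtrsim\mu$.
\end{proof}

\begin{lemma}\label{dual}
Let $U\supset T_b\bar S$ be a space of linear forms over $\K^q$ which maps
$C_b$ to $\P^2$ or $\P^3$. Suppose that the tangent line to the image has
contact at least $J$ at $P$, where $t\ll J\ll\mu$. Then the generic tangent
line has contact $\epsilon\ge J$, and the map sending a point of $C_b$ to this
line has degree $\gtrsim s\delta$.
\end{lemma}
\begin{proof}
If $\epsilon<J$, a non-zero Wronskian of degree $(1+\epsilon)(2\rho-2)+3s<q$
vanishes at $P$, which is impossible. So $\epsilon\ge J$. Suppose that the
last assertion fails. Then there is a non-constant tangent hyperplane
$w=w_0^\epsilon$ of degree $\epsilon\sigma s$, with $\epsilon\sigma\ll\delta$.

Let $\bx$ consist of the coordinates given by $U$ and a few general ones. Let
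$Z$ be the generic fibre of the conjugate pencil on $C_b$, and $\ell$ its
chord in $\bx$-space, of degree $k$. By \eqref{fib}, each affine coordinate of
$w_0$ satisfies on $Z$ an equation of degree $m=O(e/\delta k)$, whose
coefficients are forms in $\bx$ of degree $O(k+m\sigma)\ll\delta$, not all
zero on $\ell$. These coefficients are then not all zero on $Z$.

Consider these equations together with those of $\ell$ and with
$w_0^\epsilon\cdot\bx=0$. By \eqref{fib} and Lemma~\ref{bez}, the points of $Z$
are not isolated solutions. So through $z\in Z$ there passes a curve of
solutions. It dominates a geometric component $\ell_0$ of $\ell$, with
inseparable degree at most $m$. At its general point $w$ has contact at least
$\epsilon/m>k$ with $\ell_0$, and so vanishes on $\ell_0$. Hence $w(z)$
vanishes at the $\gtrsim\delta$ points of $Z\cap\ell_0$. This holds
identically in $z$, the pencil is separable, and $w$ is an $\epsilon$-th
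power. So $w(z)$ vanishes on $C_b$ to order $\epsilon$ at each of these
points. Thus $\epsilon\delta\lesssim s$, contradicting $\epsilon\gg t$.
\end{proof}

\subsection{Focal points}
Call a point $a$ of $R$ \emph{principal} if
$$a\cdot b\ge c_0\lambda(\hgt a+s\delta/e).$$
By Proposition~\ref{num} we can fix the constant $c_0>0$ so that the other
points contribute at most half of $R\cdot b$. Let $m_a$ be the multiplicity of
the branch $a$ in $\P^r$.

\begin{proposition}\label{prin}
Suppose that $\delta^2\lesssim s$. Then, uniformly for $\fp\in\P^r(\bar\K)$,
the sum of $m_a\,a\cdot b$ over the principal points $a$ above $\fp$ is
$\ll\lambda\delta^2$. In particular $t\ll e\ll\delta^2$.
\end{proposition}
\begin{proof}
The last assertion follows from the first, because principal points exist.
Note that now $\mu^2\gg s$.

Let $a$ be principa, and let $n$ be the order of contact of $\fp^\perp$ with
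$X$ at $P$. Since $C_b$ osculates $X$, we have $n\le s$. The section
$h_n\cdot\fp$ has normalized degree at most $n\lambda'+\hgt a+1$. It vanishes
on the divisor where $\fp$ and $b$ coincide, because $h_n\cdot b=0$. Hence
\begin{equation}\label{cont}
\textstyle\lambda n\gtrsim\sum m_a\,a\cdot b\gtrsim\lambda(\mu+\hgt a).
\end{equation}
Let $m$ be the multiplicity of $C_\fp$ at $P$. If $m<n$, then $\tau$ lies in
the tangent cone, which has height $O(s+m\delta)$. So in any case
$m\gtrsim\mu$, by (S3). Let $A\subset\bar S_0$ be the curve traced by $a$.

\smallskip
\emph{Step 1: points with $\deg A>\fR L$.} Here $A\not\subset\fR$, so
$\bar S_0\to\P^r$ is an immersion at $a$. By \eqref{neg},
$\|A\|^2\lesssim(\deg A)^2/s$. Therefore $\bar X\cdot a$ and $\bar X^*\cdot a$
are $\asymp\lambda\hgt a$, and $\fR\cdot a\lesssim\delta\hgt a$. In particular
$\bar X\cdot a\gtrsim\lambda\mu$.

Suppose that $a$ specializes to a point of $\bar X$ while $P$ specializes to
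$P_0$. By \eqref{fund} that point is $FP_0$, and $C_{FP_0}$ has multiplicity
at least $m$ at $P_0$. So the normal derivative used for \eqref{bb} vanishes
to order at least $m-1$ at $P_0$, and there are $O(q^2/\mu)$ such points. If
$C_P$ were singular at $a$, then \eqref{fund} would show that each of them
contributes at most $1/d$ to $\bar X\cdot a$, since the two graphs cross
transversally. As $q/\mu\ll\lambda\mu$, the point $a$ is smooth on $C_P$. So
$m_a=1$, and $-a^2\le(K+L+f)\cdot a\lesssim\delta\hgt a$.

Let $r_a$ be the multiplicity of $a$ in $R+B$. Intersecting \eqref{focal} with
$a$ gives $a\cdot b\lesssim r_a\delta\hgt a$. Hence these points contribute
$O(\delta^2s)\ll\lambda\delta^2$ in all.

\smallskip
\emph{Step 2: a fibration.} Suppose now, for a contradiction, that the
remaining principal points above $\fp$ contribute $\gtrsim\lambda\delta^2$.
Then $n\gtrsim\delta^2$ by \eqref{cont}. Some component $Z$ of $C_\fp$, of
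degree $k$ and of multiplicity $m_Z$ at $P$, has $k\le m_Zs/m$. It is nef. Let
$i$ be its coefficient in $C_\fp$. From $(C_\fp-iZ)Z\le k$ we get
$im_Z\ge m/2$.

Assume that $m_Z\ge2$. Then $Z$ has $O(k^2/m_Z^2)$ points of multiplicity
$m_Z$, and at most $s/ik$ conjugates over $\F(A)$. So $P$ has
$n'\lesssim s^2/m^2\ll s$ conjugates over $\F(A)$. Apply the
Castelnuovo--Severi inequality to $\F(P,a)$, with respect to suitable
Frobenius twists of $\F(A)$ and $\F(u)$. Together with Hurwitz's formula and
\eqref{neg} it gives $g\lesssim n'(p_a(A)+d)\ll q^2/s$, which is false.

So $m_Z=1$, $k\lesssim s/\mu\ll\mu$ and $Z^2\le k^2/s<1$. Thus $Z$ is the
generic fibre of a fibration $\phi:S_0\to Y$, and $XZ\asymp\lambda k$. The map
$X\to Y$ is separable. Otherwise $X$ would be tangent to the foliation by
fibres, giving $2g-2\le KX+2XZ$.

The conjugates of $\fp$ over $\F(Y)$ lie in $\bar S\cap\tau^\perp$, so there
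are at most $s$ of them. Hence $P$ has at least $XZ/s>k$ conjugates over
$\F(Y,\fp)$, all on $Z$. Since $(C_\fp-iZ)Z=k$, it follows that
$P\notin C_\fp-iZ$. Therefore $i=n\gtrsim\delta^2$.

\smallskip
\emph{Step 3: many special fibres.} The curves $A$ in question are horizontal
for $\bar\phi$, because $\bar X^*A\ge a\cdot b\gg\lambda k$. For each of them
$\bar X^*A\gtrsim\lambda\deg A$. Also $\bar X^*A\ge\sum m_a\,a\cdot b$, the sum
being over the points $a$ on $A$, since $\sum m_a\hgt a\le\deg A$. For the
union $A'$ of these curves, \eqref{neg} and Proposition~\ref{num}(1) give
$(\bar X^*-\bar X)A'\lesssim\delta\sqrt s\,\|A'\|\ll\bar X^*A'$. So one of them
satisfies $\bar XA\gtrsim\lambda\deg A$.

Let $FP_0\in A\cap\bar X$. By specialization, $C_{FP_0}$ contains $i$ times
the fibre $Z_0$ through $P_0$. So $Z_0$ meets $X$ only at $P_0$. By
\eqref{neg}, $A\bar Z\lesssim k\delta<XZ$. Hence \eqref{min} shows that $A$
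meets $\bar X$ in at least $\bar XA/A\bar Z\gtrsim\mu/k\gg1$ distinct points.
In particular $A\not\subset C_{F^2P_0}$, so that $iA\bar Z\le\deg A$. The
number of these points is therefore $\gtrsim\lambda i\gg\delta^2s$.

All but $O(\delta^2s)$ of the fibres $Z_0$ are irreducible. For these write
$C_{FP_0}=\theta Z_0+C'$ with $\theta$ maximal. By \eqref{min}, $C'X\le k+1$.
If $C'X>0$, a component of $C'$ meeting $X$ determines $P_0$ up to two
choices. There are $O(\delta^2s)$ exceptional curves. The union of the
non-exceptional components that arise has a degree $D$ satisfying
$\lambda D\lesssim\|X\|(D^2/s+\delta^2s)^{1/2}$, whence $D\lesssim s\delta$.

So we can find two points $P_0,P_1$ with irreducible fibre and $C'X=0$. For
both of them $\theta=d/XZ$. The two divisors $C'$ are numerically equivalent
and supported on curves orthogonal to $X$, so they are equal. We draw three
conclusions.
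\begin{enumerate}
\item[(a)] $XZ\ge\lambda k$, because $\theta k\le s$.
\item[(b)] The ratio of the linear forms $FP_0$ and $FP_1$ is a function on
$Y$. It is separating, since its divisor on $X$ is $d(P_0-P_1)$.
\item[(c)] On the normalization of $S$, the map $\phi$ is regular along $X$.
Indeed a horizontal exceptional curve lies in $C'$, together with all
exceptional curves over the same point.
\end{enumerate}

\smallskip
\emph{Step 4.} Push \eqref{focal} forward to the product of the base curve
with $\bar Y$. Its class becomes $k\lambda'f+s\bar Z$. Let $y_b$ be the image
of $b$, and let $y$ run over the other image sections, with multiplicities
$r_y$. By (a),
$$\textstyle\sum r_y\,\bar Z\cdot y\le k\lambda'-qXZ/d\lesssim k\delta .$$
By Hurwitz's formula, $-y^2=(2g(Y)-2)\bar Z\cdot y\lesssim(s\delta/k)\bar Z\cdot y$.
Intersecting with $y$ we obtain
$$y\cdot y_b\lesssim k\lambda+(s+r_ys\delta/k)\,\bar Z\cdot y .$$
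By (b), $m_a$ is at most the ramification index of $C\to\bar Y$ at $a$. So (c)
gives $\sum_{a\mapsto y}m_a\,a\cdot b\le y\cdot y_b$. Since
$a\cdot b\gg k\lambda$, summation yields $\sum m_a\,a\cdot b\lesssim\delta^2s$.
This is the desired contradiction.
\end{proof}

\section{On the threefold swept out by the chords}\label{s6}

As $P$ and $\nu$ vary, the chords sweep out an irreducible threefold
$\bar M\supset\bar S$ defined over $\fq$.

\begin{proposition}\label{three}
We have $\deg M\lesssim t$, and $M$ is smooth at $P$. There is a form $\Delta$
of degree $l\ll\delta$, non-zero on $X$, whose divisor contains the
ramification divisor of a general projection of the normalization of $M$ to
$\P^3$.
\end{proposition}
\begin{proof}
Restricting to $C_b$ and using \eqref{cast}, we get
$H_X(l)\le H_S(l)\lesssim tl^3$. If $\delta^2\gg s$, choose $t\ll l\ll\delta$.
Otherwise we may assume that Proposition~\ref{prin} applies. We then let
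$\delta/l\to\infty$ so slowly that $t\ll l^2$, that $t_1:=s/l\ll\mu$, and that
$t_1$ times the sum in that proposition is $\ll q\delta$.

Apply Lemma~\ref{clos}(1) to $X$ and $l$. The variety $T$ contains the
projection of $M$, and $l^{\dim T}\deg T\lesssim tl^3$. If $\dim T=3$ we are
done, with a Jacobian minor as $\Delta$. The only other possibility is that
Proposition~\ref{prin} applies, $\dim T=4$, and $t':=\deg T\ll l$. Then $S$
lies on a fourfold $M'\subset\P^r$ of degree $t'$ which is smooth at $P$, and
$\bar M'$ contains the chords. We rule this out.

Apply Lemma~\ref{clos}(1) again, at $l_2=ct_1/t'$, obtaining $T_2\subset T$.
We have $l_2^{\dim T_2}\deg T_2\lesssim sl_2^2$ and
$t'l^4\lesssim H_{T_2}(l)\lesssim l^{\dim T_2}\deg T_2$. For a large constant
$c$ this forces $T_2$ to be the projection of $S$. Hence
\begin{equation}\label{cut}
\text{near $P$, the surface $S$ is cut out by forms $\Phi$ of degree $O(t_1/t')$.}
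\end{equation}
Fix $J$ with $t_1\ll J\ll\mu$. Let $\Lambda$ be the component through $b$ of
$\bar M'\cap\tau^\perp$. It is a surface, smooth at $b$.

\smallskip
\emph{Case 1: all $h_j$ with $j<J$ vanish on $\Lambda$.} Lemma~\ref{dual}
applies to $U=T_b\bar M'$, which gives a map
$\pi:M'\cap b^\perp\dashrightarrow\P^3$. Consider the inverse image of the
tangent line to $\pi(C_b)$, at the generic point of $C_b$. If it were a curve
there, then \eqref{cut} and B\'ezout's theorem would give $J\lesssim t_1$. So
it contains a surface, and these surfaces sweep out the component of
$M'\cap b^\perp$ containing $C_b$. Its image has degree at most $t'$ and spans
$\P^3$. It is not a curve, as $J>t'$, so it is a surface ruled by the tangent
lines. These form a curve of degree at most $t'$ in the Grassmannian, and
$C_b$ maps to this curve with degree at most $s$. Since $t's\ll s\delta$, this
contradicts Lemma~\ref{dual}.

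\smallskip
\emph{Case 2: some $h_j$ with $j<J$ does not vanish on $\Lambda$.} By
Lemma~\ref{chord}, $\deg\ell^*\le t'$. Let $\sigma$ be the equation of a
general plane projection of $\ell^*$. It has height $O(t\lambda)$, and it
vanishes at $b$ but not on $C$. Write $R=R_1+R_2$ with
$R_1=\min(R,\operatorname{div}\sigma)$. By Proposition~\ref{num}(2),
$$-R_2^2=R_2(b+R_1)-R_2(b+R)\le R_2\cdot\operatorname{div}\sigma+O(es\delta)
\lesssim t's\delta+t\lambda e+es\delta\ll q\delta .$$
So $R_2\cdot b\ll q\delta$ by \eqref{hodge}.

By \eqref{cut}, choose $\bar\Phi$ not vanishing on $\ell^*$, and let $i_\fp$ be
their intersection multiplicity at $\fp$. Then $\sum i_\fp\lesssim t_1$. For a
branch $a$ of $C_P$ at $\fp$ we have $\operatorname{ord}_a\sigma\le m_ai_\fp$.
Indeed, over a fixed value of a general coordinate, $|\sigma|$ is the product
of the distances from the branch to the sheets of $\ell^*$, and each distance
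is at least the value of $|\bar\Phi|$ on that sheet. By Proposition~\ref{prin}
and the choice of $l$, the principal points contribute $\ll q\delta$ to
$R_1\cdot b$. Thus $R\cdot b\le\frac12R\cdot b+o(q\delta)$, contradicting
Proposition~\ref{num}(3).
\end{proof}

\section{On the reduction to maximal curves in $\P^3$}\label{s7}

\begin{theorem}\label{cover}
If $e>1$, then $X$ is a Galois quotient of an $\fq$-maximal curve with $r\le3$.
\end{theorem}

Let $D\subset M\times\bar M$ be the divisor $P'\cdot Q=0$, with fibres
$M_Q\subset M$ and $M_{P'}\subset\bar M$. Its restriction to $X\times\bar M$ is
finite over $\bar M$, and is integral over $\bar S$. Hence $D$, its general
fibres, and $M_P$ are irreducible. We use the general affine coordinates on $M$
from Proposition~\ref{three}. By Hensel's lemma, the $j$-th derivatives of the
other coordinates have a common denominator of degree $O(jl)$, non-zero on $X$.

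Call $(P',Q)\in D$ \emph{regular} if both points are smooth and the affine
cones over $T_{P'}M$ and $T_Q\bar M$ are perfectly paired. Then the net
$\pi_Q:M_Q\dashrightarrow\P^2$ cut out by $T_Q\bar M$ is \'etale at $P'$, and
likewise $\pi_{P'}$ is \'etale at $Q$. A \emph{flag} is a regular pair together
with mutually perpendicular tangent lines $v$ to $M_Q$ at $P'$ and $w$ to
$M_{P'}$ at $Q$. Each of $v,w$ determines the other linearly. A flag determines
two curves: the component $\ell$ of $M\cap w^\perp$ through $P'$, and the
component $\ell'$ of $\bar M\cap v^\perp$ through $Q$. We call the flag
\emph{flat} if $\ell\times\ell'\subset D$. In that case general points of
$\ell$ and $\ell'$, with their tangents, form flags which determine the same
two curves.

\begin{lemma}\label{flat}
The pair $(P,b)$ is regular, and the general flag is flat.
\end{lemma}
\begin{proof}
\emph{Step 1.} Near $b$, the scheme $\bar M\cap\tau^\perp$ is the smooth curve
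$\ell^*$. By Lemma~\ref{chord}, Lemma~\ref{dual} applies to $U=T_b\bar M$. So
the map $w$ which sends a point of $C_b$ to the tangent of $\pi_b(C_b)$ has
degree $\gtrsim s\delta$. If $(P,b)$ were not regular, the determinant of the
pairing would vanish on $C_b$. Then $w$ would be its kernel, of degree
$O(ls)$, a contradiction. The bound for $\deg w$ also shows that the Gauss map
of $S$ has size $\gtrsim\delta$. By (S1), the conormal $n_S\in\P^2(\K)$ of $S$
in $M$ at $P$ has height $\delta_1\gtrsim\delta$.

\emph{Step 2: the degree $e'$ of $\pi_P$ on $C$ is $O(e)$.} On a blow-up of
$\cW$ the net is a nef class $N$ of height $O(ls)$, so $N^2\lesssim e'l$. The
pencil $\nu$ is given by the lines through $n_S$. Their pull-backs therefore
contain a fixed divisor of degree $e'-e$ lying over $n_S$. By Riemann--Roch
over $\K^{1/q}$, one of these lines has height at most $\delta_1/2+1$.
Intersecting its pull-back with $N$ gives
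$(e'-e)\delta_1\le N^2+e'(\delta_1/2+1)$. Hence $e'\le3e$.

\emph{Step 3.} The curves $\ell,\ell'$ have degree at most $\deg M$. So a flag
is flat if the Taylor coefficients $c_{ij}$, $i,j\le\deg M$, of the form on
$\ell\times\ell'$ vanish. After clearing denominators, these have degree
$O(t)$ in $v$ (or in $w$), and degree $O(tl)$ in the points. They vanish at the
flag $(P,b,\tau)$, by Lemma~\ref{chord}. On the flags tangent to $C_b$ they are
sections of degree $O(ts\delta)\ll q$. Hence all these flags are flat.

Let $T$ be the surface of flags $(P',b,w)$ in which $P'$ runs over the
resulting curves $\ell$. Let $o$ be its degree over $M_b$. Take the minimal
resolution of the normalization of $M_b$, and blow up the base points of the
net, which we again denote by $N$. By adjunction and Proposition~\ref{three},
the canonical class has degree at most $O(ls)\ll\rho$ on $C_b$. So $C_b$ is nef.

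Let $\Theta$ be the push-forward from $T$ of $w^*\mathcal O(1)$. It is nef,
and $\Theta C_b\ge\deg w$. The surface $T$ maps onto
$\{(z,w):z\in w\in w(C_b)\}$, on which $N^2$ and $N\cdot w^*\mathcal O(1)$ both
equal the degree of the curve $w(C_b)$. Hence $\Theta N=oN^2$. By \eqref{rkt},
$s\delta\lesssim oe'$, and so $o\gtrsim\mu\gg t$. Since the $c_{ij}$ vanish on
$T$ and have degree $O(t)$ in $w$, all flags with $Q=b$ are flat.

\emph{Step 4.} For general $P'\in M$, the surface $M_{P'}$ meets $\bar X$ in
$d$ general points. They have at least $d/\deg M\gg t$ distinct images under
$\pi_{P'}$. By Step 3, the curves $\ell'$ through each of these points give a
surface of flat flags dominating $M_{P'}$. As the $c_{ij}$ have degree $O(t)$
in $v$, they vanish identically.
\end{proof}

The pairs $(\ell,\ell')$ thus form an irreducible family of dimension four. We
call their members \emph{lines}.

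\begin{lemma}\label{chart}
\'Etale locally at a general point of $D$, there are \'etale maps
$\chi:M\to\P^3$ and $\chi':\bar M\to\P^3$ such that $D$ is given by
$\chi\cdot\chi'=0$.
\end{lemma}
\begin{proof}
Fix a general pair $(\ell,\ell')$, and general points $P_0,P_1\in\ell$ and
$Q_0,Q_1,Q_2\in\ell'$. We work \'etale locally near these data. For $i=0,1$,
the lines through $Q_i$ are parametrized by their directions, and near $Q_i$
their total space is the blow-up of $Q_i$. So near the general points of
$\ell'$ there is a submersion $p_i$ to $\P^2$ which has these lines as fibres.
For $P'\in M_{Q_i}$, flatness shows that $M_{P'}$ is the inverse image under
$p_i$ of the straight line $\pi_{Q_i}(P')$.

Differentiating $p_0$ at $Q_1$, we see that the two pencils $\pi_{Q_0}(P')$
and $\pi_{Q_1}(P')$, $P'\in\ell$, are projectively related. So near $Q_2$, in
suitable affine coordinates, $p_0=(a_1,a_2)$ and $p_1=(a_1/c,a_2/c)$. Put
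$\chi'=(1:c:a_1:a_2)$. A line is locally determined by a point and a direction,
and $p_0,p_1$ have different fibres. Hence $\chi'$ is generically \'etale.

The map $\chi'$ sends $M_{P'}$ into a plane whenever
$P'\in M_{Q_0}\cup M_{Q_1}$. Join a point of $M_{Q_0}$ near $P_0$ to a point of
$M_{Q_1}$ near $P_1$ by a line. Its partner lies in two such surfaces, so it is
sent to a straight line. We obtain a four-dimensional family in this way, and
hence all lines are sent to straight lines. Every $M_{P'}$ contains a line in
the general direction through each general point, so it is sent into a plane
$\chi(P')$. Regularity shows that $\chi$ is generically \'etale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
By Lemma~\ref{coll}, the conjugates of $\chi$ over $\F(M)$ differ from $\chi$
by collineations. So $\chi$ is a rational map on a normal Galois cover
$\hat M\to M$, whose group $G$ lies in $\mathrm{PGL}_4$. Since $D$ is invariant
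under conjugation, the same lemma gives $\chi'=A\bar\chi$ for a matrix $A$. By
Bertini's theorem the divisor $\hat D=\{\chi\cdot A\bar\chi=0\}$ is
irreducible. So the inverse image of $D$ is the union of the translates of
$\hat D$.

Let $Q$ be generic in $M_P$. Then $Q$ is generic in $\bar M$, and $(P,Q)$ is
regular. As $\chi(P')$ is the tangent plane to $\chi'(M_{P'})$, both $\chi$ and
the cover are \'etale above $P$. Let $\hat X$ be the normalization of a
component of the inverse image of $X$. It is a Galois cover of $X$. After a
translation, $\hat D$ contains the graph of $F$ on $\hat X$.

The divisor $D$ is smooth at $(P,b)$ and at $(F^2P,b)$, and no non-trivial
element of $G\times1$ preserves $\hat D$. So by \eqref{fund}, for generic
$z\in\hat X$ the moving part of the divisor cut out by $A\bar\chi(Fz)$ is
either $qz$, or $qz+\varphi(z)$ with $\varphi$ a lift of $F^2$. The first is
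impossible since $\hat X$ is not rational. So $\varphi$ is purely inseparable
of degree $q^2$, and acts as $-q$ on the Jacobian. It is therefore the
Frobenius of an $\fq$-maximal model of $\hat X$. Up to fibres, the form
$\chi\cdot A\bar\chi$ has the divisor \eqref{fund} for this model. Hence
$r\le3$ for $\hat X$.
\end{proof}

\section{On maximal curves in $\P^3$}\label{s8}

\begin{theorem}\label{space}
If $r=3$ and $e>1$, then $q$ is a cube and $X\cong\GK$.
\end{theorem}

Let $\Phi(\bx)=0$ be the equation of $S$. Put $\gamma=\nabla\Phi$ and
$a=\gamma(P)$. The line $\tau^\perp$ joins $a$ and $b$, and its points other
than $a$ have height at least $\lambda-O(s)$. By Proposition~\ref{num}(2), it
meets $\bar S$ at $a$ with multiplicity at least
$s-1-O(s\delta/\lambda)\ge2$. Thus
\begin{equation}\label{tang}
\bar\Phi(a)=0,\qquad\nabla\bar\Phi(a)\cdot b=0 .
\end{equation}
Let $0,1,n,q$ be the order sequence of $X$. As $C_b$ is integral, $n\le s$. The
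Wronskian expression for the osculating plane $b$ gives $q\le(n+1)\lambda'$.
Hence
$$c:=s-n\lesssim1+s\delta/\lambda,\qquad\text{so}\quad c\ll s,\quad(c+1)^2\ll\rho .$$
In particular $n$ is a power of $p$, and $\tau$ is defined over $\K^n$.

\begin{lemma}\label{contact}
The general tangent plane of $S$ has contact at least $n$.
\end{lemma}
\begin{proof}
Write $\gamma=\alpha^\epsilon$, with $\epsilon$ the largest possible power of
$p$, and suppose that $\epsilon<n$. For $j<n$ with $j\ll\lambda/s$, the part of
degree $j$ of $\Phi$ on the tangent plane has size $O(js)$ and vanishes on
$\tau$. By (S1) and (S3) it vanishes on $S$. So $\epsilon\to\infty$. In the same
way, a function of size $O(s)$ which is a $p$-th power on $X$ is a $p$-th power
on $S$.

\emph{Step 1: $\delta\asymp s$.} Since $\epsilon<n$, we have
$\tau^\perp=(\alpha\wedge d\alpha(\tau))^\epsilon$, the tangent line to
$\gamma(X)$. So $a$ determines $\tau$, and $\tau$ determines $P$. Thus
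$\gamma(X)$ has genus $g$. By \eqref{neg}, it does not lie in
$\operatorname{Sing}\bar S$ and has degree $\gtrsim d$. It differs from
$\bar X$, as $a\ne b,x$. By \eqref{hilb}, some form of degree $O(\lambda)$
vanishes on $\bar X$ but not on $\bar S$. By \eqref{hilb} again, some form of
degree $O(\lambda)$ vanishes on $\bar X$ but not on $\gamma(X)$. The points $a$
and $b$ coincide on a divisor of normalized degree $q+\hgt a-\lambda'$. Hence
$q\lesssim\lambda\hgt a$, so that $\hgt a\asymp\delta\asymp s$.

Now let $y$ be a function on $S$ of size $O(\theta)$, where $1\le\theta\ll s$.
Restriction to $C_b$ and \eqref{cast} show that the polynomials of degree $l$
in $\bx$ and $j$ in $y$ span a space of dimension $O((l+j\theta)^3)$ on $S$. So
$y$ satisfies an irreducible equation of degree $O(1)$ in $y$ and $O(\theta)$
in $\bx$. It is separable in $y$, since otherwise its $\bx$-gradient would be
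$\gamma$. Thus $y$ extends to an algebraic function on $\P^3$, unramified at
$P$, whose differential has size $O(\theta)$ on $S$.

\emph{Step 2.} The line $\alpha\wedge d\alpha(\tau)$ has height
$\lambda'/\epsilon\ll\lambda$. So $d\alpha$ has rank one on $S$, and
$\alpha\wedge d\alpha$ is a map of size $O(s)$. It is an $(n/\epsilon)$-th power
on $X$, hence on $S$. We obtain a rational map $\Lambda$ from $S$ to the
Grassmannian of lines with $\Lambda(P)^n=\tau$. Its size is
$\asymp\kappa:=\lambda/s$, and $\kappa\lesssim s$.

The linear form $\bx^{q/n}$ vanishes on $\Lambda$ along $X$. Removing $X$ from
the divisors of its two components, we find a map $\beta$ on $S$ with
$$\beta\in\Lambda,\qquad\beta\cdot\bx^{q/n}=0,$$
of size at most $q/n-d/s+O(\kappa)\lesssim s$. Write $\beta=\beta_0^{q/nm}$ with
$m\ge1$ minimal, so that $\beta_0\cdot\bx^m=0$. We shall use the following
remark.
\begin{equation}\label{line}
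\text{If $\bx^m$ lies on a line of size $\theta$, then $m\le\theta$.}
\end{equation}
Indeed, on a general plane section, $\bx^m$ is the intersection of that line
with a constant plane. If $m>1$, then $d\beta_0\ne0$ and
$d\beta_0\cdot\bx^m=0$. So $m\lesssim s$ by \eqref{line}, and $\beta$ is a
$p$-th power.

\emph{Step 3: $\beta$ has size $O(\kappa)$.} We may assume that $\kappa\ll s$.
The differential of $\Lambda$ takes values in the two-dimensional space $E$ of
homomorphisms $\Lambda\to\F(S)^4/\Lambda$ which kill $\beta$. It has rank two,
because $\Lambda$ and $d\Lambda(\tau)$ span the plane $(P^{q/n})^\perp$, of
height $\gg s$. By Step 1 it extends to a linear map $\Xi$, of size
$O(\kappa)$, on the tangent space of $\P^3$. The quadratic form $\det\Xi$
vanishes on the tangent plane of $S$, which has size $\gg\kappa$. So
$\det\Xi=0$ by Gauss's lemma. The image of $\Xi$ is then $E$, and $\beta$ is
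the kernel of a matrix of size $O(\kappa)$.

\emph{Step 4.} Hence $\beta_0$ has size $O(m/n)=O(1)$. It is non-constant, and
plane sections have gonality $\gtrsim s$. So $m\asymp s$. Extend $\beta_0$ to
$\P^3$ by Step 1. Let $P'$ be either $P$ or the generic point of $S$, and
consider the algebraic function $\varphi=\beta_0\cdot P'^m$ near $P'$. It has
bounded degree. Its differential at $P'$ is non-zero, by \eqref{line} and (S1).
On $S$ it equals $-\beta_0\cdot(\bx-P')^m$. So it vanishes on the tangent plane
to order at least $\min(\epsilon,m)\to\infty$, and hence identically. Thus
$\varphi$ is a local equation of the tangent plane, which therefore has contact
at least $m$. This gives $\epsilon\ge m$.

The linear form $\beta_0(P)^{1/m}$ has height $O(1)$. So it does not vanish on
$T_PS$, nor, by (S3), on $\tau$. Hence $T_PS$ has contact exactly $m$ with $X$,
and $m\ge n$. This contradicts $\epsilon<n$.
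\end{proof}

\begin{lemma}\label{form}
We have $\Phi=\bx\cdot A\bx^n$ for a constant matrix $A$.
\end{lemma}
\begin{proof}
Let $E$ be a general plane section, with equation $G=0$. Its tangents have
contact at least $n>s/2$. So $E$ and its dual curve $E'$ have the same genus,
which is at least $\rho$. Hence $\deg E'\gg c+1$.

Write $G(z,\alpha z+\beta)=\sum g_j(\alpha,\beta)z^j$. The $g_j$ with $c<j<n$
vanish on $E'$. Suppose that they are not all zero, and take the largest $j<n$
with $g_j\ne0$. For $0<i<n-j$ we have
$D_\beta^{(i)}g_j=D_\alpha^{(i)}g_{j+i}=0$. Also $\deg_\beta g_j\le c+n-j$. So
$g_j$ has at most $c+1$ distinct roots in $\beta$, a contradiction. Therefore
all derivatives of $\Phi$ of order strictly between $c$ and $n$ vanish. By
Lucas's theorem, $\Phi=\sum x_i^n\Phi_i$ with $\deg\Phi_i=c$.

Accordingly write $G=\sum_{i=0}^2x_i^nG_i$. For $z\in E$, the form
$\sum z_i^nG_i$ vanishes on the tangent at $z$. The condition that a line lie
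in a member of the system $\langle G_i\rangle$ is given by minors of degree at
most $3c$. It holds on $E'$, and so it holds for all lines. By Bertini's
theorem the $G_i$ are $c$-th powers of linear forms, with $c$ a power of $p$.
As $G$ is reduced, $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{space}]
Now $\gamma=A\bx^n$, and $A$ has rank at least three because $\rho>0$. The form
$\bar\Phi(\gamma)$ is the $n$-th power of a form of degree $n+1$. So
$\gamma(S)\subset\bar S$, by \eqref{tang} and (S1).

Suppose that $A$ is invertible, and let $A_i$ be its entrywise $n^i$-th power.
The form $\nabla\bar\Phi(\gamma)\cdot\bx^q$ is the $n^2$-th power of an
irreducible form of degree $q/n^2+1\ll\lambda$. By \eqref{tang} that form is a
scalar multiple of $\Phi$. So $q=n^3$ and $A_3A_1\propto A_2^{\mathsf T}$.
Hence $A_0^{\mathsf T}A_2^{\mathsf T}\propto A_1$, and $A_0^{\mathsf T}A_3$ is
scalar. But then $\nabla\bar\Phi(b)\cdot a\propto(P\cdot b)^n=0$. This is
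impossible, since $b$ is a simple point of $\bar S\cap\tau^\perp$.

So $A$ has rank three. Let $O$ be the point with $AO^n=0$. Then
$\gamma(S)\subset\bar S\cap O^\perp$ is a curve. So $S$ is a cone with vertex
$O$ over a Hermitian curve $E$ of degree $n+1$, and $O$ is rational. As
$\gamma(S)$ has positive genus, $FO\notin O^\perp$. Therefore
$\bx\cdot\bx^q=\eta+z^{q+1}$, where $\eta$ involves only the coordinates of the
plane of $E$.

Let $\varphi$ send a point of $E$ to the residual intersection of its tangent.
By \eqref{tang}, the point $F(\zeta)$ lies on the tangent to $\bar E$ at
$\gamma(\zeta)$ for all $\zeta\in E$. So $F=\gamma$ or $F=\gamma\varphi$ on $E$.
As $q>n$, the latter holds, and $q=n^3$. Choose coordinates in which $E$ is
$x^n+x=y^{n+1}$. Then $\varphi$ is the $n^2$-th power map, so $\eta$ is a
constant multiple of $x^q+x-y^{q+1}$. On $E$ this equals $(y^{n^2}-y)^{n+1}$.
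After scaling $z$, the curve $X$ satisfies $z^{n^2-n+1}=y^{n^2}-y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $e=1$, apply Theorem~\ref{herm}. Otherwise $X=\hat X/G$ as in
Theorem~\ref{cover}. The curves $\hat X$ have genus at least $g$, so our results
apply to them too. Thus $\hat X$ is $\cH$, or is $\GK$ by Theorem~\ref{space},
or satisfies Theorem~\ref{herm}. In the last case $G$ lifts to $\cH$, so that
$X$ is a Galois quotient of $\cH$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Below $Cq^{3/2}$, consecutive numbers $q^2/2m$ differ by $O(q)$. Above it,
$X=Y/G$ with $2g(Y)=q^2/m_0+O(q)$, where $m_0$ is $1$ or $q^{1/3}$. Hurwitz's
formula and the inequality $|G|\,\#X(\fq)\ge\#Y(\fq)$ give
$2g=q^2/(m_0|G|)+O(q)$.
\end{proof}

\end{document}
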